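\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\CT}{\mathcal T}
\newcommand{\CS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

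\title{Analytic continuation of implicit exponential functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F(t,z)$ be an entire function built from polynomials by finitely many additions, multiplications and exponentiations, and let $\varphi$ be a holomorphic germ defined implicitly by $F(t,\varphi(t))=0$.

We prove a conjecture of Wilkie, that $\varphi$ can be continued analytically to all but countably many points of $\CC$. In fact, $\varphi$ continues along every rectifiable path which avoids a fixed countable set. This yields new cases of Zilber's quasiminimality conjecture. We also show that for two equations in two unknowns, continuation can fail along a whole sector of rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By \emph{a term} we mean an element of the smallest ring of entire functions on $\CC^n$ which contains the complex polynomials and is closed under $f\mapsto e^f$. Thus exponentials may be nested to any depth. If $F(t,z)$ is entire and $F(a,b)=0\neq \partial_zF(a,b)$, then there is a unique holomorphic germ $\varphi$ at $a$ with $\varphi(a)=b$ and $F(t,\varphi(t))=0$. We call $\varphi$ \emph{an implicit germ of $F$}. This paper is about the following question:

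\medskip
\emph{If $F$ is a term, to which points of $\CC$, and along which paths, can an implicit germ of $F$ be continued analytically?}
\medskip

The question comes from Zilber's quasiminimality conjecture, according to which every subset of $\CC$ definable in $\langle\CC,+,\cdot,\exp\rangle$ is countable or co-countable. As a first step towards it, Wilkie conjectured in \cite{W1} that an implicit germ of a term can be continued to all but countably many points, and in \cite{W2} he developed a general approach to quasiminimality through continuation along generic segments. Boxall \cite{Boxall} proved that sets of the form $\{t:\exists\bar z\ F(t,\bar z)=0\}$, with $F$ a term, are countable or co-countable. His theorem concerns the existence of some root, and does not follow a given one. For another approach to quasiminimality see Bays and Kirby \cite{BK}, and for the case of complex powers see Gallinaro and Kirby \cite{GK}.

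For general entire $F$ much less is true. By Sto\"ilow, every path can be approximated by paths along which $\varphi$ continues. By Gross, if $F=f(z)-t$ then $\varphi$ continues along almost every ray. Eremenko \cite{E2} asked whether the latter holds for all entire $F$, and Nadi \cite{Nadi} recently gave an example where continuation fails on every ray. Also, by Eremenko \cite{E1}, a holomorphic family of entire functions can lose all of its zeros on a Cantor set of parameters.

Our main theorem proves Wilkie's conjecture, in a stronger form:

\begin{thm}\label{thm-main}
Let $\varphi$ be an implicit germ at $a\in\CC$ of a term $F(t,z)$. Then there is a countable set $\Sigma\subseteq\CC$ such that $\varphi$ can be continued analytically along every rectifiable path $\gamma\colon[0,1]\to\CC$ with $\gamma(0)=a$ and $\gamma((0,1])\cap\Sigma=\emptyset$.

In particular, $\varphi$ continues to every point outside $\Sigma$, and along all but countably many rays from $a$.
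\end{thm}

So Eremenko's question has a positive answer for terms. We deduce Theorem~\ref{thm-main} from Theorem~\ref{thm-escape}, which says that a root cannot escape to infinity at a generic value of the parameter. That theorem allows any number of parameters and arbitrary holomorphic coefficients. It can therefore be iterated, which gives quasiminimality for formulas with any number of alternating quantifiers, provided that each quantifier ranges over the isolated roots of a term:

\begin{cor}\label{cor-qm}
Let $\CS$ be the smallest collection of subsets of the spaces $\CC^n$ which contains the zero sets of terms, is closed under complements and countable unions, and contains
\[\{x\in\CC^n: (x,z)\in X \text{ for some isolated zero $z$ of } F(x,\cdot)\}\]
whenever $X\subseteq\CC^{n+1}$ is in $\CS$ and $F$ is a term. Then every subset of $\CC$ in $\CS$ is countable or co-countable.
\end{cor}

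Finally, we show that Theorem~\ref{thm-main} has no analogue for two equations, even if one asks only for almost every ray and does not nest exponentials. Let
\[P(t,z,w)=tz^6+8z^5-(4-i)z^3w-izw^2,\]
and consider the system
\begin{equation}\label{system}
e^{iz^6}+e^{iw^6}=1,\qquad e^{P(t,z,w)}+e^{P(t,w,z)}=1 .
\end{equation}

\begin{thm}\label{thm-two}
The system \eqref{system} has a solution $(t_0,z_0,w_0)$, with $-\frac12<\Re t_0<0$ and with nonzero Jacobian in $(z,w)$, whose implicit germ $z(t)$ has the following properties.
\begin{enumerate}
\item Along no ray from $t_0$ with slope in $(-\frac1{20},\frac1{20})$ can $z(t)$ be continued to the imaginary axis.
\item Some linear combination of the germs $z(t_0+e^{2\pi ij/64}u)$, $j=1,\dots,64$, cannot be continued along any segment of length $1$ from $u=0$.
\end{enumerate}
\end{thm}

We add a few comments on these statements.

\begin{rem}
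\begin{enumerate}
\item Rectifiability is needed to prevent escape. The loops around $0$ and $1$ lift under $(\log x,\log(1-x))$ to paths on the curve $e^u+e^v=1$ with displacements $(2\pi i,0)$ and $(0,2\pi i)$. Concatenating their translates we obtain, for every $\lambda>0$, a path on which $u\to\infty$ and $v/u\to\lambda$. So a root of $e^z+e^{tz}-1$ can escape at every $t=\lambda>0$.
\item The condition $F(x,\cdot)\equiv0$ is a countable conjunction of equations. Hence $\CS$ contains every set defined with one quantifier. It also contains the sets of \cite{Boxall}, because by Hurwitz's theorem an entire function with a zero has a zero on a line defined over $\QQ(i)$.
\item Theorem~\ref{thm-two} shows that for systems, continuation along segments as in \cite{W2} fails whether ``generic'' refers to cardinality, category or measure. We neither prove nor refute Zilber's conjecture.
\end{enumerate}
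\end{rem}

\subsection{On the proof}
Assume that a root $z$ escapes while $t$ travels a finite distance. Then in the coordinates $(t,\log z)$ the zero set of $F$ contains arcs which are nearly vertical. In Section~\ref{sec-points} we choose a point on each arc by random bisection, so that at no scale is it accidentally close to a zero of a term.

In Section~\ref{sec-exp} we expand all terms, along this sequence of points, as convergent series in exponential monomials. The construction is modelled on that of grid-based and complex transseries, see \cite{DMM,vdH1,vdH2}. The difficulty is that the zeros of $F$ lie exactly where distinct monomials have the same size, so leading terms might cancel. We exclude this by ordering the monomials according to their speed of oscillation, and using Ax's theorem at each speed. It follows that $F$ does not vanish at the chosen points, which is absurd.

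Section~\ref{sec-two} is independent of the others. There the two unknowns take turns: one is held almost constant while the other grows past it. Alternating between two registers in this way is a familiar device in analog computation, see \cite{Branicky}.

\section{Preliminaries}

\subsection{Rings of terms}
We fix a domain $D\subseteq\CC^m$, with coordinates $t$, and a countable $\QQ$-algebra $\CK$ of holomorphic functions on $D$ which is closed under $f\mapsto e^f$.

\begin{defn}
A point $t_0\in D$ is \emph{$\CK$-generic} if no nonzero element of $\CK$ vanishes at $t_0$.
\end{defn}

When $m=1$, all but countably many points are $\CK$-generic.

For $X=(X_1,\dots,X_l)$, let $\CK[X]^E$ be the smallest ring of functions on $D\times\CC^l$ which contains $\CK$ and the $X_i$ and is closed under exponentiation. Allowing also the $X_i^{-1}$ we get a ring $\CK[X^\pm]^E$ of functions on $D\times(\CC^*)^l$. We define $\CC[X^\pm]^E$ similarly. These rings are closed under $\partial/\partial X_i$.

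We need an intermediate ring. Let $\CT_l$ be the smallest ring of holomorphic functions on $D\times\CC^l$ which contains $\CK$ and the $X_i$, is closed under exponentiation, and contains $H/X_i$ whenever it contains $H$ and this quotient is holomorphic. Clearly $\CT_l\subseteq\CK[X^\pm]^E$.

\begin{lem}\label{taylor}
Let $H\in\CT_l$.
\begin{enumerate}
\item The derivative $\partial H/\partial X_i$, and all Taylor coefficients of $H$ with respect to $X_i$ at $X_i=0$, are in $\CT_l$.
\item For every $N\geq1$ we can write $H=\sum_{\beta\in\{0,\dots,N\}^l}X^\beta H_\beta$, where $H_\beta\in\CT_l$ depends only on $t$ and on those $X_i$ with $\beta_i=N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Each of the two properties holds for the generators and is preserved by ring operations and exponentiation. If $H=H'/X_j$ then $\partial_iH=(\partial_iH'-\delta_{ij}H)/X_j$, and the Taylor coefficients of $H$ are those of $H'$, shifted if $j=i$ and divided by $X_j$ otherwise.

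(2) By (1), in Taylor's formula $H=\sum_{k<N}X_i^kH_k+X_i^NH_N$ all the $H_k$, including the remainder $H_N$, are in $\CT_l$. Apply this to each variable in turn.
\end{proof}

We also use Dickson's lemma: a subset of $\NN^l$ has finitely many minimal elements for the coordinatewise order.

\subsection{A consequence of Ax's theorem}

\begin{fact}[\cite{Ax}]\label{ax}
If $f_1,\dots,f_N$, with $N\geq1$, are entire functions of one variable which are $\QQ$-linearly independent modulo constants, then $\CC(f_1,\dots,f_N,e^{f_1},\dots,e^{f_N})$ has transcendence degree at least $N+1$ over $\CC$.
\end{fact}

\begin{lem}\label{indep}
Let $\lambda_1,\dots,\lambda_s\in\CC$ be $\QQ$-linearly independent, $s\geq 1$, and let $c\in(\CC^*)^s$. If $\phi\in\CC[U_1^\pm,\dots,U_s^\pm]^E$ is nonzero, then so is the function $\xi\mapsto\phi(c_1e^{\lambda_1\xi},\dots,c_se^{\lambda_s\xi})$.
\end{lem}
\begin{proof}
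There are $Q_1,\dots,Q_k$, $\QQ$-linearly independent modulo constants, such that for $R_j=\CC[U^\pm,e^{\pm Q_1},\dots,e^{\pm Q_j}]$ we have $Q_j\in R_{j-1}$ and $\phi\in R_k$. Indeed, adjoin the exponentials in $\phi$ one at a time. When a new exponent depends on the previous $Q_j$, divide these by a common denominator instead of adjoining it.

Let a bar denote restriction to the given curve. We show by induction on $j$ that $\xi,\bar U_1,\dots,\bar U_s,e^{\bar Q_1},\dots,e^{\bar Q_j}$ are algebraically independent. The functions $\lambda_1\xi,\dots,\lambda_s\xi,\bar Q_1,\dots,\bar Q_j$ are $\QQ$-linearly independent modulo constants. For $j=0$ this is our assumption. For $j>0$ it holds because, by induction, restriction is injective on $R_{j-1}$ and $\xi$ is transcendental over its image. These $s+j$ functions and their exponentials lie in $\CC(\xi,\bar U,e^{\bar Q_1},\dots,e^{\bar Q_j})$, so Fact~\ref{ax} completes the step. Thus restriction is injective on $R_k$.
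\end{proof}

\section{Generic points on an escaping path}\label{sec-points}

In this section and the next we fix a rectifiable path $\gamma\colon[0,1]\to D$ whose endpoint $t_0=\gamma(1)$ is $\CK$-generic, and an \emph{unbounded} continuous function $z\colon[0,1)\to\CC$. We use the coordinate $x=\log z$, and let
\[\CE=\{G(t,e^x):G\in\CK[X_1^\pm]^E\}.\]
This is a countable ring of holomorphic functions on $D\times\CC$, closed under exponentiation and $\partial_x$. We write $\Delta(p,r)$ for the closed polydisc in $\CC^{m+1}$ with center $p$ and radius $r$.

\begin{prop}\label{points}
There are points $p_n=(t_n,x_n)$, with $t_n\to t_0$ and $\Re x_n\to+\infty$, such that each $(t_n,e^{x_n})$ lies on the path $(\gamma,z)$ and the following holds.

Let $G\in\CE$, let $\rho_n\to0$ be positive, and put
\[g_n(\tau,\xi)=G(t_n+\rho_n\tau,\,x_n+\rho_n\xi).\]
Assume that along some subsequence the $g_n$ are uniformly bounded on compact sets and $g_n(0,\cdot)$ converges to an entire function $g\not\equiv0$. Then $g(0)\neq0$.
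\end{prop}

\begin{proof}
For large $n$ there is an interval on which $|z|\geq n$, and at whose left and right ends $|z|$ equals $n$ and $3n$. These intervals tend to $1$. Choose a continuous branch $x$ of $\log z$ there, and stop when $x$ first reaches distance $1$ from its initial value. We get an arc in $D\times\CC$ whose projection to $D$ has length at most $\varepsilon_n$, where $0<\varepsilon_n\to0$.

Fix $n$. We build a binary tree of subarcs, with this arc at depth $0$. An arc $I$ of depth $k$ starts at a point $(t_I,x_I)$ and ends when $|x-x_I|$ first equals $2^{-k}$. Its first child is the arc of depth $k+1$ which starts where $I$ does, and its second child starts where the first one ends. By the triangle inequality both are contained in $I$. We choose a branch of the tree by fair coin tosses, and let $p=(t(p),x(p))$ be the limit of the initial points of its arcs.

\begin{claim}\label{spread}
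Given that the branch contains an arc $I$ of depth $k$, for every $a\in\CC$ and $j\geq1$ the probability that $|x(p)-a|<8^{-j}2^{-k}$ is at most $(7/8)^j$.
\end{claim}
\begin{proof}[Proof of Claim]
The children of an arc of depth $d$ start at $x$-distance $2^{-d-1}$ from each other, so one of them starts at distance at least $2^{-d-2}$ from $a$. Its first descendant of depth $d+3$ stays at distance at least $2^{-d-3}$ from $a$. Given the arc of depth $d$, this descendant is chosen with probability $1/8$. Apply this for $d=k,k+3,\dots,k+3(j-1)$.
\end{proof}

For $G\in\CE$ and $N\geq1$, call an arc $I$ of depth $k$ \emph{$(G,N)$-regular} if $G$ is defined and bounded by $N$ on $\Delta((t_I,x_I),3\cdot2^{-k})$, and the function $f_I(\xi)=G(t_I,x_I+2^{-k}\xi)$ satisfies $\max_{|\xi|\leq1}|f_I|\geq1/N$. By the theorems of Montel and Hurwitz, $f_I$ then has at most $A_N$ zeros in $|\xi|\leq2$, and $|f_I|\geq\eta_{N,j}>0$ at all points of $|\xi|\leq 1$ whose distance from these zeros is at least $8^{-j}$. The constants depend only on their subscripts.

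For each pair $(G,N)$ choose $j=j(G,N)$, independently of $n$, so that $\sum_{G,N}A_N(7/8)^{j(G,N)}\leq\frac12$. We discard a branch in two cases.

The first case is that for some $(G,N)$ the branch contains a $(G,N)$-regular arc, and for the first such arc $I$, of depth $k$, the point $2^k(x(p)-x_I)$ is at distance less than $8^{-j(G,N)}$ from one of the above zeros of $f_I$. By the Claim this has probability at most $\frac12$.

The second case is that the branch contains an arc, of some depth $k$, whose projection to $D$ is longer than $\sqrt{\varepsilon_n}\,2^{-k}$. The maximal arcs of this kind do not overlap, so this has probability at most $\sqrt{\varepsilon_n}$.

For large $n$ some branch remains, and we let $p_n$ be its point. If this branch contains a $(G,N)$-regular arc, then Cauchy's estimate on the polydisc of the first one gives
\begin{equation}\label{lower}
|G(p_n)|\geq\eta_{N,j(G,N)}-O(N\sqrt{\varepsilon_n}).
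\end{equation}

Now let $G,\rho_n,g$ be as in the statement, and let $I_n$ be the arc on the $n$-th branch whose depth $k$ satisfies $\rho_n/2<2^{-k}\leq\rho_n$. It starts at $p_n+\rho_n(\tau_n,\xi_n)$, with $\tau_n\to0$ and $|\xi_n|\leq1$. Along our subsequence $g_n(\tau_n,\cdot)\to g$ locally uniformly. The maximum of $|g|$ on a disc of radius $\frac12$ with center in $|\xi|\leq1$ is bounded away from $0$. Hence $I_n$ is $(G,N)$-regular for a fixed $N$ and all large $n$ in the subsequence, and \eqref{lower} gives $g(0)\neq0$.
\end{proof}

We fix such points $p_n$. For functions $G,G'$ we write $G\preceq G'$ if $G(p_n)=O(G'(p_n))$, and $G\prec G'$ if $G(p_n)=o(G'(p_n))$. We write $G\asymp G'$ if $G\preceq G'\preceq G$. Since $\CE$ is countable we may pass to a subsequence and assume two things: each $G\in\CE$ vanishes either at almost all or at only finitely many $p_n$, and all quotients $G(p_n)/G'(p_n)$ which are eventually defined converge in $\CC\cup\{\infty\}$. Then any two elements of $\CE$ are comparable.

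\section{Expansions in monomials}\label{sec-exp}

Our aim here is to show that a nonzero element of $\CK[z]^E$ vanishes at only finitely many of the points $(t_n,e^{x_n})$.

\subsection{Series}
Let $\fM$ be a torsion-free group of units of $\CE$ which contains $e^x$. We refer to its elements as \emph{monomials}.

\begin{defn}
An \emph{$\fM$-function} is a function of the form
\begin{equation}\label{pres}
G=\fm_0\,H(t,\fn_1,\dots,\fn_l),
\end{equation}
where $H\in\CT_l$, $\ \fm_0,\fn_1,\dots,\fn_l\in\fM$, and $\fn_i\preceq1$ for all $i$.
\end{defn}

The $\fM$-functions form a subring of $\CE$: to add two of them, factor out the larger of the two monomials $\fm_0$. Writing $H=\sum_\alpha h_\alpha(t)X^\alpha$ and collecting equal monomials, we obtain \emph{the expansion}
\[G=\sum_{\fm\in\fM}c_\fm(t)\,\fm,\qquad c_\fm=\sum_{\fm_0\fn^\alpha=\fm}h_\alpha .\]
Its \emph{support} is the set of $\fm$ with $c_\fm\not\equiv0$. In a basis of the group generated by $\fm_0$ and the $\fn_i$, the expansion is the Laurent series of a holomorphic function on some $D\times(\CC^*)^r$. So all its subseries converge, expansions add and multiply formally, and a product of two nonzero subseries is nonzero. For the moment the expansion is attached to the presentation \eqref{pres}.

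Let $\|\cdot\|$ be the supremum norm on a fixed closed polydisc in $D$ centered at $t_0$.

\begin{lem}\label{estimate}
Let $S$ be a nonempty subset of the support of $G$, and put $G_S=\sum_{\fm\in S}c_\fm\fm$. Let $\ell$ be the word length with respect to a finite subset of $S$ which generates the same group as $S$. Then $S$ has a $\preceq$-largest element $\fd$, and:
\begin{enumerate}
\item For every $C\geq1$,
\[\sum_{\fm\in S}\|c_\fm\|\,C^{\ell(\fm)}\sup_n\Bigl|\frac{\fm(p_n)}{\fd(p_n)}\Bigr|<\infty .\]
In particular $G_S\preceq\fd$.
\item Assume that $\rho_n\to0$, and that $\fm/\fm(p_n)\to1$ uniformly on $\Delta(p_n,\rho_n)$ for each $\fm\in S$. Then $G_S=G_S(p_n)+o(\fd(p_n))$ uniformly there.
\end{enumerate}
\end{lem}
\begin{proof}
The set $A=\{\alpha:\fm_0\fn^\alpha\in S\}$ has finitely many minimal elements. Let $\fd$ be the largest of the corresponding monomials. Since $\fn_i\preceq1$, there is $K$ such that $|(\fm_0\fn^\alpha/\fd)(p_n)|\leq K^{1+|\alpha|}$ for all $\alpha\in A$ and all $n$. Subgroups of $\ZZ^r$ are undistorted, so $\ell(\fm_0\fn^\alpha)=O(1+|\alpha|)$. As $H$ is entire in $X$, we get (1). In (2), for large $n$ we have $|\fm|\leq2^{\ell(\fm)}|\fm(p_n)|$ on the polydisc for all $\fm\in S$, so dominated convergence applies.
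\end{proof}

\subsection{Speeds}
For $\fm\in\fM$ let $\fm^\dagger=\partial_x\fm/\fm\in\CE$. We call it \emph{the speed} of $\fm$. Note that $(\fm\fn)^\dagger=\fm^\dagger+\fn^\dagger$.

\begin{defn}
The group $\fM$ is \emph{tame} if every $\fm\in\fM$ which is not an integer power of $e^x$ satisfies:
\begin{enumerate}
\item[(M1)] $\fm^\dagger\succ1$.
\item[(M2)] $\fm^\dagger$ is an $\fM$-function, with an expansion supported on monomials $\fn$ such that $\fn^\dagger\prec\fm^\dagger$.
\item[(M3)] If $\rho_n=O(1/|\fm^\dagger(p_n)|)$ then, uniformly on $\Delta(p_n,\rho_n)$,
\[\fm^\dagger=(1+o(1))\,\fm^\dagger(p_n),\qquad \partial_{t_i}\fm/\fm=O(\fm^\dagger(p_n)).\]
\end{enumerate}
\end{defn}

For $\fm=e^{kx}$ with $k\neq0$ we have $\fm^\dagger=k$, and (M2), (M3) hold trivially. So in a tame group they hold for all $\fm\neq1$, and all such $\fm$ have $\fm^\dagger\succeq1$.

\begin{prop}\label{nocancel}
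Let $\fM$ be tame, and let $G$ be an $\fM$-function with a nonzero expansion, whose support has largest element $\fd$. Then $G\asymp\fd$.
\end{prop}
\begin{proof}
We begin with the essential case.

\begin{claim}\label{units}
Let $u_1,\dots,u_s\in\fM$ be multiplicatively independent, with $u_j(p_n)\to c_j\in\CC^*$. If $\phi\in\CK[U_1^\pm,\dots,U_s^\pm]^E$ is nonzero then $\phi(t_0,c)\neq0$.
\end{claim}
\begin{proof}[Proof of Claim]
We use induction on $s$. For $s=0$ this is the genericity of $t_0$. Let $s>0$ and $\rho_n=1/\max_j|u_j^\dagger(p_n)|$. No $u_j$ is a power of $e^x$, so $\rho_n\to0$ by (M1). Along a subsequence, $\lambda(u)=\lim\rho_nu^\dagger(p_n)$ defines a nonzero homomorphism from $\langle u_1,\dots,u_s\rangle$ to $\CC$. After a change of basis we may assume that $u_1,\dots,u_r$ is a basis of its kernel. Then $r<s$, and $\lambda(u_{r+1}),\dots,\lambda(u_s)$ are $\QQ$-linearly independent.

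Some Taylor coefficient of $\phi$ at $U_{r+1}=\dots=U_s=1$ is a nonzero element of $\CK[U_1^\pm,\dots,U_r^\pm]^E$. By induction it does not vanish at $(t_0,c_1,\dots,c_r)$. So $\phi(t_0,c_1,\dots,c_r,\cdot)$ is nonzero, and by Lemma~\ref{indep} so is
\[g(\xi)=\phi\bigl(t_0,c_1e^{\lambda(u_1)\xi},\dots,c_se^{\lambda(u_s)\xi}\bigr).\]
By (M3), the functions $u_j(t_n+\rho_n\tau,x_n+\rho_n\xi)$ and their inverses are uniformly bounded on compact sets, and for $\tau=0$ they converge to $c_je^{\lambda(u_j)\xi}$. Proposition~\ref{points}, applied to $\phi(t,u_1,\dots,u_s)\in\CE$, gives $\phi(t_0,c)=g(0)\neq0$.
\end{proof}

We return to $G$, and may assume $\fd=1$. In \eqref{pres}, say that $\fn_i\prec1$ for $i\leq k$ and $\fn_i\asymp1$ for $i>k$. The $\beta\in\NN^k$ with $\fm_0\fn_1^{\beta_1}\cdots\fn_k^{\beta_k}\asymp1$ are pairwise incomparable, hence finite in number. Let $S$ be the set of $\fm\asymp1$ in the support. Then $G_S$ is the sum of these finitely many monomials, each multiplied by the corresponding Taylor coefficient of $H$ evaluated at $(t,\fn_{k+1},\dots,\fn_l)$. By Lemma~\ref{taylor}(1), $G_S=\phi(t,u_1,\dots,u_s)$ for some $u_j$ and $\phi$ as in the Claim. Here $\phi\neq0$ because its Laurent coefficients are the $c_\fm$ with $\fm\in S$. So $G_S\asymp1$, while $G-G_S\prec1$ by Lemma~\ref{estimate}.
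\end{proof}

In particular, for tame $\fM$ the zero function has only the zero expansion. Hence expansions do not depend on presentations.

\subsection{Adding exponentials}
Let $\fM$ be tame. We call an $\fM$-function \emph{purely large} if all monomials in its support are $\succ1$. These functions form an additive group, and we put
\[\fM^+=\{e^{kx+L}:k\in\ZZ,\ L\text{ a purely large $\fM$-function}\}.\]

\begin{prop}\label{step}
Assume that $\fM$ is tame and $\fM\subseteq\fM^+$. Then $\fM^+$ is tame, and the exponential of every $\fM$-function is an $\fM^+$-function.
\end{prop}
\begin{proof}
Let $L=\sum_{\fm\in S}c_\fm\fm$ be purely large, with support $S\neq\emptyset$. In the finitely generated group $\langle S\rangle$, the subgroups $\{\fn:\fn^\dagger\preceq\fm^\dagger\}$ are saturated and form a chain. So $S$ splits into finitely many classes according to the speed up to $\asymp$. By Lemma~\ref{estimate} each class has a largest element. We may therefore choose $\fa\in S$ for which $\Theta=\fa\fa^\dagger$ is largest, and among such elements we take one of largest speed. Every $\fm\in S$ satisfies $\fm\succ1$ and $\fm\fm^\dagger\preceq\Theta$, so $1\preceq\fm^\dagger\prec\Theta$.

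Differentiating a presentation of $L$ and using (M2) and Lemma~\ref{taylor}(1), we see that $\partial_xL$ is an $\fM$-function. Its expansion is obtained by expanding each $\fm^\dagger$ in
\begin{equation}\label{derivative}
\partial_xL=\sum_{\fm\in S}c_\fm\,\fm\,\fm^\dagger .
\end{equation}
By Proposition~\ref{nocancel} and (M2), every monomial in its support is $\preceq\Theta$ and has speed $\prec\Theta$.

\begin{claim}
$\partial_xL\asymp\Theta$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\fN=\{\fn\in\fM:\fn^\dagger\prec\fa^\dagger\}$, a subgroup of $\fM$. We compute the part of \eqref{derivative} which is supported on
\[T=\{\fn\in\fa\fN:\fn\asymp\Theta\}.\]
Let $\fm\in S$. If $\fm^\dagger\succ\fa^\dagger$ then $\fm\fm^\dagger\prec\Theta$ by the choice of $\fa$, so $\fm$ contributes nothing. If $\fm^\dagger\preceq\fa^\dagger$ then the support of $\fm^\dagger$ lies in $\fN$, so $\fm$ can contribute only if $\fm\in\fa\fN$. In this case $\fm^\dagger-\fa^\dagger\prec\fa^\dagger$, and hence $\fm\preceq\fa$. By Proposition~\ref{nocancel}, the expansions of $\fm^\dagger$ and $\fa^\dagger$ have no monomials $\succ\fa^\dagger$, and have the same nonzero part $\Lambda$ on the monomials $\asymp\fa^\dagger$. Thus the part of \eqref{derivative} on $T$ is
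\[\Lambda\cdot\sum_{\fm\in S\cap\fa\fN,\ \fm\asymp\fa}c_\fm\fm .\]
This is a product of two nonzero series, so it is nonzero. Now apply Proposition~\ref{nocancel} to $\partial_xL$.
\end{proof}

The speed of $e^{kx+L}$ is $k+\partial_xL\asymp\Theta$, so we have (M1) and (M2). It also follows that $\fM^+$ is torsion-free.

For (M3), let $\rho_n=O(1/|\Theta(p_n)|)$. By (M3) for $\fM$, every $\fn\in\fM$ of speed $\prec\Theta$ satisfies $\fn/\fn(p_n)\to1$ on $\Delta(p_n,\rho_n)$. So Lemma~\ref{estimate}(2) gives $\partial_xL=(1+o(1))\partial_xL(p_n)$ there. Next, let $S'\subseteq S$ be one of the speed classes, with largest element $\fd$ and word length $\ell$. For large $n$ and all $\fm\in S'$ we have, on the polydisc,
\[|\fm|\leq2^{\ell(\fm)}|\fm(p_n)|,\qquad|\partial_{t_i}\fm/\fm|\leq C\ell(\fm)|\fd^\dagger(p_n)|,\qquad|\partial_{t_i}c_\fm|\leq C\|c_\fm\|.\]
By Lemma~\ref{estimate}(1), $\partial_{t_i}L_{S'}=O((\fd\fd^\dagger)(p_n))=O(\Theta(p_n))$. Summing over the classes gives (M3). So $\fM^+$ is tame.

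Finally, let $G$ be as in \eqref{pres}. The set $A=\{\alpha:\fm_0\fn^\alpha\preceq1\}$ is closed upwards. Choose $N$ larger than all coordinates of its minimal elements. Then membership in $A$ is not affected by increasing a coordinate which is at least $N$. Lemma~\ref{taylor}(2) gives $G=L+B$, where
\[L=\sum_{\beta\notin A}\fm_0\fn^\beta H_\beta(t,\fn),\qquad B=\sum_{\beta\in A}\fm_0\fn^\beta H_\beta(t,\fn),\]
and $L$ is purely large. The function $B$ is an element of some $\CT_{l'}$ evaluated at monomials $\preceq1$, hence so is $e^B$. Thus $e^G=e^Le^B$ is an $\fM^+$-function.
\end{proof}

\begin{cor}\label{nonzero}
If $F\in\CK[z]^E$ is nonzero then $F(t_n,e^{x_n})\neq0$ for large $n$.
\end{cor}
\begin{proof}
Let $\fM_0=\{e^{kx}:k\in\ZZ\}$ and $\fM_{h+1}=\fM_h^+$. Then $\fM_0\subseteq\fM_1$, and the operation $\fM\mapsto\fM^+$ preserves inclusions. By induction and Proposition~\ref{step}, the $\fM_h$ form an increasing chain of tame groups, and $F(t,e^x)$ is an $\fM_h$-function for some $h$. Its expansion is nonzero, so by Proposition~\ref{nocancel} it has the size of a monomial. Monomials have no zeros.
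\end{proof}

\section{The main theorem}

We keep $D\subseteq\CC^m$ and $\CK$ as above.

\begin{thm}\label{thm-escape}
Let $F\in\CK[z]^E$ be nonzero, and let $\gamma\colon[0,1]\to D$ be a rectifiable path with $\CK$-generic endpoint $\gamma(1)$. If $z\colon[0,1)\to\CC$ is continuous and $F(\gamma(s),z(s))=0$ for all $s$, then $z(s)$ has a finite limit as $s\to1$.
\end{thm}
\begin{proof}
If $z$ were unbounded, the points of Proposition~\ref{points} would be zeros of $F$, contradicting Corollary~\ref{nonzero}. So the cluster set of $z$ at $1$ is a nonempty compact connected set of zeros of $F(\gamma(1),\cdot)$. The Taylor coefficients of $F$ at $z=0$ lie in $\CK$ and are not all zero, so $F(\gamma(1),\cdot)\not\equiv0$. Hence the cluster set is a point.
\end{proof}

Theorem~\ref{thm-main} is the case of the next result in which $D=\CC$ and $\CK$ is generated by $t$ and the constants occurring in $F$.

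\begin{cor}\label{continue}
Let $m=1$, and let $\varphi$ be an implicit germ at $a\in D$ of some $F\in\CK[z]^E$. There is a countable $\Sigma\subseteq D$ such that $\varphi$ continues, as a simple root of $F$, along every rectifiable path in $D$ which starts at $a$ and afterwards avoids $\Sigma$.
\end{cor}
\begin{proof}
Let $Z$ be the irreducible component of the analytic curve $F=0$ which contains $(a,\varphi(a))$. The zeros of $\partial_zF$ on $Z$ form a discrete set. Let $\Sigma$ consist of their projections to $D$ and of the points which are not $\CK$-generic. Suppose that $\varphi$ has been continued along $\gamma$ on $[0,s_*)$. The graph of the continuation lies in $Z$. By Theorem~\ref{thm-escape} it converges to a point of $Z$ over $\gamma(s_*)$. There $\partial_zF\neq0$, so the implicit function theorem extends the continuation through $s_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-qm}]
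Call $X\subseteq\CC^n$ \emph{good} if for every domain $D\subseteq\CC$ and every holomorphic $f\colon D\to\CC^n$, the set $f^{-1}(X)$ is countable or co-countable in $D$. It is enough to show that all sets in $\CS$ are good. Zero sets of terms are good, and good sets are closed under complements and countable unions. An isolated zero of order $k$ of $F(x,\cdot)$ is a simple zero of $\partial_z^{k-1}F$ at which the lower derivatives vanish. So it remains to show that if $X$ is good and $F$ is a term, then
\[Y=\{x:\exists z\ \ F(x,z)=0\neq\partial_zF(x,z),\ (x,z)\in X\}\]
is good.

Given $f$, choose $\CK$ such that $F(f(t),z)\in\CK[z]^E$. The set of $(t,z)$ with $F(f(t),z)=0\neq\partial_zF(f(t),z)$ has countably many connected components $Z_j$, and each is covered by countably many graphs of holomorphic functions on discs. As $X$ is good, the set $X'=\{(t,z):(f(t),z)\in X\}$ is countable or co-countable in each graph, and hence by connectedness in each $Z_j$. Any two points of $D$ can be joined by a polygonal path whose other points avoid a given countable set. So by Corollary~\ref{continue} each $Z_j$ projects onto a co-countable subset of $D$. Therefore $f^{-1}(Y)$, which is the projection of $X'\cap\bigcup_jZ_j$, is countable or co-countable.
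\end{proof}

\section{On systems of two equations}\label{sec-two}

In this section we prove Theorem~\ref{thm-two}. We start with an observation. If $a,b$ are continuous functions on an interval with $e^a+e^b=1$ and $|e^b|\leq\kappa\leq\frac12$, then $a$ stays within $2\kappa$ of one fixed element of $2\pi i\ZZ$. We then say that $a$ is \emph{frozen}.

\subsection{A switching lemma}
The next lemma describes a situation in which $a$ is released and $b$ comes to rest. We write $\Delta f$ for an increment $f(s')-f(s)$ with $s<s'$.

\begin{lem}\label{switch}
Let $\varepsilon>0$ be sufficiently small, and let $\alpha,\beta\in\CC^*$ with $\kappa=|\beta/\alpha|\leq\varepsilon$. Let $t,a,b$ be continuous complex functions on $[s_-,s_+]$, with $e^a+e^b=1$ and $\Re b(s_-)\leq\log\kappa$. Assume that all increments satisfy
\begin{enumerate}
\item[(i)] $|\Delta t-\alpha\Delta a-\beta\Delta b|\leq\varepsilon(|\alpha\Delta a|+|\beta\Delta b|)+|\beta|$,
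\item[(ii)] $\Re(\Delta t/\beta)\geq\frac1{20}|\Delta t/\beta|$ and $\Re(\Delta t/\alpha)\leq-\frac1{20}|\Delta t/\alpha|$.
\end{enumerate}
Let the \emph{switching time} $\hat s$ be the first time at which $\Re b=\log\kappa$, or $s_+$ if there is none. Then $\Re b\leq1$ throughout, and with absolute implied constants:
\begin{enumerate}
\item On $[s_-,\hat s]$ we have $a-a(s_-)=O(\kappa)$, and both $b-b(s_-)$ and $(t-t(s_-))/\beta$ are $O(|\Re b(s_-)|)$.
\item On $[\hat s,s_+]$ we have $|b-b(\hat s)|\leq\kappa^{-1/2}$ and
\[a-a(\hat s)=(1+O(\varepsilon))\,(t-t(\hat s))/\alpha+O(\sqrt\kappa).\]
\end{enumerate}
\end{lem}
\begin{proof}
On $[s_-,\hat s]$ we have $|a-a_0|\leq2\kappa$ for some $a_0\in2\pi i\ZZ$. By (i), $\Delta b=(1+O(\varepsilon))\Delta t/\beta+O(1)$ there. Since $\Re(b-b(s_-))\leq|\Re b(s_-)|$, (ii) gives (1).

For $s\geq\hat s$ put $\zeta=(t-t(\hat s))/\beta$, $\ d=b-b(\hat s)$ and $q=\alpha(a-a_0)/\beta$. By (i),
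\begin{equation}\label{q}
q=\zeta-d+O\bigl(\varepsilon|\zeta|+\varepsilon|d|+1\bigr).
\end{equation}
Let $\rho=\kappa^{-1/2}$. As long as $|d|\leq\rho$, this gives the formula for $a$ in (2), and then by (ii)
\begin{equation}\label{cone}
\Re(a-a_0)\leq-\tfrac1{40}|a-a_0|+O(\sqrt\kappa).
\end{equation}
In particular $|e^b|=|1-e^a|\leq e$, so $\Re b\leq1$ and $\Re d\leq1+\log(1/\kappa)$.

It remains to see that $|d|$ never reaches $\rho$. Otherwise there is an interval $J$ on which $|d|$ goes from $\rho/2$ to $\rho$ and stays between these values. On $J$ we have $\Re d>0$. Indeed, if $\Re d\leq0$ then $a$ is within $2\kappa$ of a point of $2\pi i\ZZ$, which must be $a_0$ by \eqref{cone}. Then $q=O(1)$, and \eqref{q} and (ii) give $\Re d\geq|d|/40-O(1)>0$.

Thus $|\Re d|/\rho$ is as small as we like on $J$. So $\Im d$ has constant sign on $J$ and changes by at least $\rho/3$. By (ii), the numbers $\zeta$ and $-i\Im d$ lie in a fixed sector of opening $\pi/2+\arccos\frac1{20}<\pi$. By \eqref{q}, $q$ stays in an open half-plane bounded by a line through $0$, and hence so does $a-a_0$. Now
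\[e^b=-(a-a_0)\,E(a-a_0),\qquad E(\xi)=(e^\xi-1)/\xi .\]
By \eqref{cone}, $\xi=a-a_0$ satisfies $|\xi|<1$ or $\Re\xi<0$. In the first case $|E(\xi)-1|<1$. In the second, $E(\xi)$ is the quotient of $1-e^\xi$ and $-\xi$, which both have positive real part. So $E(a-a_0)$ avoids $(-\infty,0]$. Therefore $\Im b$ changes by at most $3\pi$ on $J$, a contradiction.
\end{proof}

\subsection{One cycle}
We denote the four exponents in \eqref{system} by $a=iz^6$, $b=iw^6$, $A=P(t,z,w)$ and $B=P(t,w,z)$. With $h(\mu)=-8+(4-i)\mu+i\mu^2$ we have
\[A=z^6\Bigl(t-\frac{h(w/z^2)}z\Bigr),\qquad B=w^6\Bigl(t-\frac{h(z/w^2)}w\Bigr).\]
A path $t(s)=s+iy(s)$, defined on a compact interval in $(-\infty,0]$, is \emph{admissible} if $1\leq y\leq2$ and $y$ is $\frac1{20}$-Lipschitz. Then $|\arg\Delta t|<3^\circ$. We shall also use $14^\circ<\arctan\frac14<14.1^\circ$.

\begin{defn}
Let $R>0$ with $R^6\in2\pi\ZZ$. A solution $(t,z,w)$ of \eqref{system} \emph{has level $R$} if
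\[\Re t\geq-\frac9R,\quad|z-R|\leq R^{-6},\quad\frac{\sqrt R}2\leq|w|\leq2\sqrt R,\quad R^{-1/4}\leq\arg w\leq\frac\pi8 .\]
\end{defn}

\begin{prop}\label{cycle}
Let $R$ be sufficiently large. Let $(z(s),w(s))$, for $s\in[s_1,s_*]$, be a continuous solution of \eqref{system} along an admissible path, which has level $R$ at $s_1$. Then there is $s_4\in[s_1,s_*]$ such that on $[s_1,s_4]$
\begin{equation}\label{bounds}
\sqrt R/4\leq|z|,|w|\leq2R^2,\qquad R^{-2}\leq|s|\leq9/R,
\end{equation}
and either $s_4=s_*$, or at $s_4$ the solution $(t,w,z)$ has some level $R'\geq R^2/2$.
\end{prop}
\begin{proof}
All estimates are uniform as $R\to\infty$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. The proof has three steps, and \eqref{bounds} will be clear in each of them. If $s_*$ is reached during a step, we stop and put $s_4=s_*$.

\medskip
\noindent\textbf{Step 1: $w$ grows from $\sqrt R$ to $R^2$.}
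Write $\mu=w/R^2=\xi+i\eta$ and $\mu_1=\mu(s_1)$. Let
\[T=\{\mu:\ |\mu|\geq\tfrac14R^{-3/2},\ \ \tfrac12R^{-1/4}\leq\arg\mu\leq\tfrac\pi7,\ \ \xi\leq\tfrac32\}.\]
On $T$ we have $0\leq\eta\leq\xi/2$. Let $s_2$ be the first time at which $\mu\in\partial T$ or $|z-R|=1$. On $[s_1,s_2]$ we have $B=w^6(iy+O(R^{-1/2}))$, so $\Re b<-R$ and $\Re B<-R$. Hence $a$ and $A$ are frozen, and $z-R$ is negligible. Up to negligible errors it follows that
\begin{equation}\label{motion}
Rs=\Re h(\mu),\qquad(\mu-\mu_1)\bigl(4-i+i(\mu+\mu_1)\bigr)=R\,(t-t(s_1)).
\end{equation}
On $T$ we have $\Re h(\mu)=-8+4\xi+\eta-2\xi\eta\leq-\frac54$, so $s\leq-1/R$.

If $|\mu|\leq1/R$ then by \eqref{motion}, up to a negligible error, $\mu-\mu_1$ lies in the sector of arguments $[10^\circ,18^\circ]$. So $\mu$ is interior to $T$. If $|\mu|\geq1/R$ then $\mu_1=o(\mu)$, and \eqref{motion} gives
\[\Bigl|\arg\mu+\arctan\frac{\xi-1}{4-\eta}\Bigr|\leq\arctan\frac1{20}+o(1).\]
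The fraction is at least $-\frac14$, so $\arg\mu<\pi/7$. For $\xi=\frac32$ it is at least $\frac18$, so $\xi<\frac32$. Therefore at $s_2$ we have $\arg\mu=\frac12R^{-1/4}$, and the last display gives $|\xi-1|\leq\frac15+o(1)$. From now on $\xi\in[\frac34,\frac54]$ denotes this value. By \eqref{motion}, $s_2\leq-2/R$.

\medskip
Put $W=R^2\xi$ and $y_0=y(s_2)$, and let $Q$ be the polydisc on which $|t-iy_0|$, $|z/R-1|$ and $|w/W-1|$ are at most $R^{-1/5}$. On $Q$ we have
\begin{equation}\label{Bsize}
B=w^6\bigl(t+(8+o(1))/W\bigr),
\end{equation}
and up to factors $1+o(1)$ we have the partial derivatives
\begin{gather*}
a_z=6iR^5,\qquad b_w=6iW^5,\qquad B_t=W^6,\qquad B_z=-(4-i)W^3,\\
A_t=R^6,\qquad A_z=6iy_0R^5,\qquad A_w=-R^3h'(\xi).
\end{gather*}
As $Q$ is convex, the same coefficients apply to increments within $Q$.

\medskip
\noindent\textbf{Step 2: $w$ comes to rest.}
Let $s_3$ be the first time after $s_2$ at which the solution meets $\partial Q$, or $\Re B=-R$, or $s=-1/R$. On $[s_2,s_3]$ the increments of $A$ are negligible. So hypothesis (i) of Lemma~\ref{switch} holds for $(a,b)$, with $\varepsilon=o(1)$ and
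\[\alpha=-\frac{y_0}{R^6},\qquad\beta=\frac{h'(\xi)}{6iR^3W^5}.\]
Here $\kappa$ is of order $R^{-7}$. The argument of $h'(\xi)=4+i(2\xi-1)$ lies in $[7^\circ,21^\circ]$, so that of $\Delta t/\beta$ lies in $[66^\circ,86^\circ]$. Thus (ii) holds.

Since $\Re b(s_2)=O(W^6R^{-1/4})$, the lemma gives $\hat s-s_2=O(R^{-5/4})$, and on $[s_2,s_3]$ it gives
\[w=W(1+O(R^{-1/4})),\qquad z=R+O(1).\]
So $\partial Q$ is not met. Also, $\Im w^6=-\Re b\geq-1$ and $s\leq-1/R$, so by \eqref{Bsize} we have $\Re B\leq-W^6/(2R)$. Hence $s_3=-1/R$, and $s_3-\hat s\geq1/(2R)$. By part (2) of the lemma, $\Im z^6=-\Re a\geq R^5/5$ at $s_3$. Thus $\Im z(s_3)\geq\frac1{40}$.

\medskip
\noindent\textbf{Step 3: $z$ starts to grow.}
Let $s_4$ be the first time after $s_3$ at which the solution meets $\partial Q$, or $\Im z=\frac1{80}$, or $|z-R|=R^{2/3}$. On $[s_3,s_4]$ we have $\Re a\leq-R$, so $b$ is frozen. Hence $w-R'$ is negligible, for some positive $R'=W(1+O(R^{-1/4}))$ with $R'^6\in2\pi\ZZ$. In particular $\partial Q$ is not met. Up to negligible errors, and factors $1+o(1)$ in each term,
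\begin{equation}\label{incr}
\Delta A=R^6\Delta t+6iy_0R^5\Delta z,\qquad\Delta B=W^6\Delta t-(4-i)W^3\Delta z .
\end{equation}
Eliminating $\Delta z$ we obtain hypothesis (i) for $(A,B)$, with $\varepsilon=o(1)$ and
\[\alpha=\frac{4-i}{6iy_0R^5W^3},\qquad\beta=\frac1{W^6}.\]
Now $\kappa$ is of order $1/R$, and $\arg(\Delta t/\alpha)\in[100^\circ,108^\circ]$, so the lemma applies again.

Before the new switching time $\hat s$ we have $\Delta A=O(1)$, so by \eqref{incr}
\[z-z(s_3)=(1+o(1))\frac{iR}{6y_0}\,(t-t(s_3))+o(1).\]
After it, part (2) of the lemma and \eqref{incr} give
\[z-z(\hat s)=(1+o(1))\frac{W^3}{4-i}\,(t-t(\hat s))+o(1).\]
The first main term is $O(1)$ and has nonnegative imaginary part. The second has argument in $[10^\circ,18^\circ]$. So $\Im z>\frac1{80}$ throughout. Hence $|z(s_4)-R|=R^{2/3}$, we have $s_4>\hat s$, and $\arg z(s_4)$ is positive and of order $R^{-1/3}$.

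Finally, by \eqref{Bsize}, the inequality $\Re B\leq1$ gives $s\leq-7/W$ on $[s_3,s_4]$. By part (2) of the lemma $\Re B(s_4)=O(\sqrt R)$, so $s_4=-(8+o(1))/R'$. Thus $(t,w,z)$ has level $R'$ at $s_4$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm-two}}
We first find the base point. Take $R$ large with $R^6\in2\pi\ZZ$, and let $w_0=\sqrt R\,e^{i\pi/12}$, so that $b=-R^3$. The first equation of \eqref{system} has a solution $z_0$ with $z_0-R$ negligible. The function $A(t,z_0,w_0)$ is affine in $t$ with slope $z_0^6$, and takes a value in $2\pi i\ZZ$ at some point $t_1=\frac{3i}2-(8+o(1))/R$. On the disc $|t-t_1|\leq R^{-7}$ the function $e^B$ is negligible, while on its boundary $|e^A-1|$ is of order $1/R$. By Rouch\'e's theorem the second equation has a solution $t_0$ in this disc. Then $(t_0,z_0,w_0)$ has level $R$. Up to a negligible error the Jacobian in $(z,w)$ is $a_zA_w$, which is of order $R^8$ and so is nonzero.

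The system is symmetric in $z$ and $w$, so Proposition~\ref{cycle} can be iterated. A continuous solution on a compact interval is bounded, and hence passes through only finitely many levels. By \eqref{bounds}, every continuous solution along an admissible path which starts at $(t_0,z_0,w_0)$ therefore satisfies $s\neq0$ and
\begin{equation}\label{blowup}
\tfrac14|s|^{-1/4}\leq|z(s)|,\,|w(s)|\leq162\,|s|^{-2}.
\end{equation}

Let $Z$ be the irreducible component of the solution set through the base point. It is a curve, on which the zeros of the Jacobian are discrete. All but countably many rays from $t_0$ avoid the projections of these zeros. Consider such a ray, pointing to the right with slope in $(-\frac1{20},\frac1{20})$. Suppose that the germ $(z(t),w(t))$ has been continued along it for $s<s_*$, where $s_*<0$. By \eqref{blowup} it has a cluster point on $Z$ over $t(s_*)$, and the implicit function theorem extends it through $s_*$. So it continues for all $s<0$, and by \eqref{blowup} we have $z\to\infty$ as $s\to0$.

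If a germ can be continued along a closed segment from its center, then it can be continued along all nearby ones. Hence $z(t)$ cannot be continued to the imaginary axis along any ray of the sector. This proves (1).

For (2), given $c\in\CC^{64}$ let $\Phi_c(u)=\sum_jc_j\,z(t_0+e^{2\pi ij/64}u)$. For $|v|=1$, let $V_v$ be the linear space of those $c$ for which $\Phi_c$ continues along $[0,v]$. Since $2\pi/64<2\arctan\frac1{20}$, some $e^{2\pi ij/64}v$ points into the above sector, and the segment of length $1$ from $t_0$ in this direction crosses the imaginary axis. By (1), $V_v$ misses the $j$-th basis vector, so it is a proper subspace. Choose $c$ outside $V_v$ for all $v$ in a countable dense subset of the unit circle. The set of $v$ with $c\in V_v$ is open and misses a dense set, so it is empty. This ends the proof of Theorem~\ref{thm-two}. \qed

\end{document}
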